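\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Intermediate curvature and splitting in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete manifold of topological type $M^{n-m}\times\T^{m-1}\times\R$ with nonnegative $m$-intermediate curvature splits whenever $m^2-mn+m+n>0$, in every dimension $n$, and that this fails for all other pairs $(n,m)$. This removes the restriction $n\le7$ from a theorem of Chen--Hong. We also weaken the curvature assumption to a spectral one, with the optimal range of the parameter. For closed manifolds, we complete the list of pairs $(n,m)$ for which the obstruction of Brendle--Hirsch--Johne and its rigidity hold. The main tool is a recursion theorem for singular $\mu$-bubbles that leaves the metric unchanged and uses only the Hausdorff dimension of the singular set.
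\end{abstract}

\maketitle

\section{Introduction}

Bochner's formula shows that $M^{n-1}\times\Sp^1$ carries no metric of positive Ricci curvature. The solution of the Geroch conjecture by Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL} shows that $\T^n$ carries no metric of positive scalar curvature. Brendle--Hirsch--Johne \cite{BHJ} placed these two facts in one family: for $n\le7$, the manifold $M^{n-m}\times\T^m$ has no metric of positive $m$-intermediate curvature. Here and below $M$ is closed. Rigidity was proved by Chu--Kwong--Lee \cite{CKL} for $n\le5$ and by Xu \cite{Xu} for $n=6$.

For open manifolds and $n\le7$, the scalar curvature case was treated by Chodosh--Li \cite{CL} and J.~Zhu \cite{ZhuJ}, and S.~Chen \cite{Chen} found an obstruction for intermediate curvature. J.~Chen and Hong recently proved the corresponding splitting theorem.

\begin{theorem}[\cite{CH}]\label{thm:CH}
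Let $3\le n\le7$, $1\le m\le n-1$ and $m^2-mn+m+n>0$. Let $N^n$ be complete and oriented, with nonnegative $m$-intermediate curvature and a smooth proper map of nonzero degree to $M^{n-m}\times\T^{m-1}\times\R$. Then $N$ is isometrically covered by $E\times\R^m$, where $E$ is closed and $\Ric_E\ge0$.
\end{theorem}

We recall the curvature conditions from \cite{BHJ,CH}.

\begin{definition}
Let $e_1,\dots,e_n$ be an orthonormal basis of $T_xN$ and let $P$ be the span of $e_1,\dots,e_m$. Writing $K$ for sectional curvature and $R$ for scalar curvature, set
\[
C_m(P)=\sum_{p=1}^m\sum_{q=p+1}^nK(e_p,e_q)=\frac R2-\sum_{m<p<q}K(e_p,e_q).
\]
Let $C_m(x)$ be the minimum over all $m$-planes $P\subset T_xN$. For $\gamma\ge0$, we say that $N$ has \emph{nonnegative spectral $(\gamma,m)$-intermediate curvature} if $-\gamma\Delta u+C_mu\ge0$ for some positive $u\in C^2(N)$. For $\gamma=0$ this means $C_m\ge0$.
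\end{definition}

Throughout, $n\ge3$, $1\le m\le n-1$, and
\[
d=n-m,\qquad \kappa=m^2-mn+m+n=2-(m-1)(d-2).
\]
Thus $\kappa>0$ exactly when $m\in\{1,n-2,n-1\}$ or $(n,m)=(5,2)$. For these pairs we put
\[
\gamma(n,m)=\frac{2(m^2-mn+m+n)}{m^2-mn+2n-2}=\frac{2\kappa}{\kappa+d-2}.
\]
Its values are $\frac4{n-1}$, $2$ and $\frac{2n}{n-1}$ for $m=1$, $n-2$ and $n-1$, and $\gamma(5,2)=1$.

Chen--Hong showed that $\kappa>0$ is necessary when $n\le7$. The bound $n\le7$ itself comes from the regularity of minimizing hypersurfaces. Our two main results remove it and determine all triples $(n,m,\gamma)$ for which splitting holds.

\begin{theorem}\label{thm:main}
Let $n\ge3$ be arbitrary, and assume $\kappa>0$ and $0\le\gamma<\gamma(n,m)$. Let $(N^n,g)$ be complete, connected and oriented, with nonnegative spectral $(\gamma,m)$-intermediate curvature. Suppose that there are $\beta\in H^1_c(N;\mathbb Z)$ and $\alpha_1,\dots,\alpha_{m-1}\in H^1(N;\mathbb Z)$ with
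\begin{equation}\label{eq:top}
\beta\smile\alpha_1\smile\dots\smile\alpha_{m-1}\ne0\quad\text{in }H^m_c(N;\R).
\end{equation}
Then $\Ric\ge0$, and $N$ is isometrically covered by $E\times\R^m$ with $E$ closed.

Condition \eqref{eq:top} holds if $N$ admits a smooth proper map of nonzero degree to $M^{n-m}\times\T^{m-1}\times\R$. In that case $N$ is isometric to $Z\times\R$, where $Z$ is closed and isometrically covered by $E\times\R^{m-1}$.
\end{theorem}

\begin{theorem}\label{thm:examples}
If $\kappa\le0$, then $\Sp^{n-m}\times\T^{m-1}\times\R$ has a complete metric with uniformly positive $m$-intermediate curvature. If $\kappa>0$ and $\gamma\ge\gamma(n,m)$, it has a complete metric with nonnegative spectral $(\gamma,m)$-intermediate curvature whose Ricci curvature is somewhere negative.
\end{theorem}

The case $m=1$ of Theorem \ref{thm:main} is the spectral splitting theorem of \cite{APX,CMMR}. For $m=n-1$ and $n\le7$, the same range of $\gamma$ was obtained by Chai--Sun \cite{CS}, and Liu \cite{Liu} proved an obstruction in that range in all dimensions under a spin assumption. For $n\le7$, a spectral version of Theorem \ref{thm:CH} is announced in \cite[Section 1.3]{CH}, with the constant specified only for $m=n-1$. The principal new case is $m=n-2$. There we know of no earlier result valid in all dimensions, even for $\Sp^2\times\T^{n-2}$ with $C_{n-2}>0$.

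Closed manifolds are allowed in Theorem \ref{thm:main}. For them one further infinite family splits.

\begin{theorem}\label{thm:biric}
Let $N^n$ be closed, connected and oriented, with $C_2\ge0$. If \eqref{eq:top} holds with $m=2$, then $\Ric\ge0$ and $N$ is isometrically covered by $E\times\R^2$ with $E$ closed.
\end{theorem}

\begin{corollary}\label{cor:closed}
No manifold $M^{n-m}\times\T^m$ admits a metric with $C_m>0$ if and only if $m^2-mn+2n-2\ge0$. Every metric with $C_m\ge0$ on every such manifold is covered by a product $E\times\R^m$ if and only if $m^2-mn+2n-2>0$.
\end{corollary}

Indeed, $m^2-mn+2n-2=2-(m-2)(d-2)$. This number is positive exactly when $m\le2$, $d\le2$ or $(n,m)=(6,3)$, and it is zero exactly at $(7,3)$ and $(7,4)$. Theorems \ref{thm:main} and \ref{thm:biric} cover $m\le2$ and $d\le2$, after passing to the orientation cover. The three remaining pairs are covered by \cite{BHJ}, with rigidity at $(6,3)$ by \cite{Xu}. The counterexamples are those of \cite{Xu}.

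\subsection{Idea of proof}
We slice $N$ by weighted $\mu$-bubbles, following the quantity $\frac12R-\Delta f-a|\nabla f|^2$ with $a>\frac12$. Suppose that a slice has a singular set $\mS$. We add to the weight $f$ the logarithms of two Riesz potentials of a measure on $\mS$. This creates curvature of Hardy type near $\mS$. It pays for a prescribed mean curvature that keeps the next slice a compact subset of the regular part. The coefficient $a$ stays above $\frac12$, and all second fundamental forms are retained.

When $m=n-2$, the last slice is a closed surface satisfying an inequality of Willmore type, which contradicts the Gauss--Bonnet theorem if $C_{n-2}>0$. For rigidity we stretch the metric along a direction of negative Ricci curvature. We then slice in the stretched metric but apply Gauss--Bonnet in the original one.

\subsection{A comparison with other treatments of singularities}
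Dimension descent for scalar curvature is now available in all dimensions through conformal blow-up of the singular set. See Bi--Hao--He--Shi--Zhu \cite{BHHSZ}, Brendle--Wang \cite{BW} and Bi--Zhu \cite{BZ}. From these works we take the use of potentials that blow up along $\mS$, together with the shielding idea of Lesourd--Unger--Yau \cite{LUY}. In high dimensions the schemes of \cite{BW,BZ} run with $a<\frac12$, and they rely on Minkowski or packing estimates for $\mS$. This does not suffice for $m=n-2$: since $a=1/\gamma$, Theorem \ref{thm:examples} shows that splitting is false once $a\le\frac12$. Our descent makes no conformal change near $\mS$.

Deforming a metric to detect Ricci curvature goes back to Kazdan \cite{Kaz}. The one-sided deformation we use appears for scalar curvature in \cite{ZhuJ} and in G.~Zhu's Llarull type theorem \cite{ZhuG}. For $m=2$ we test stability with harmonic forms as in \cite{Pal}, and we use a foliation as in \cite{BBN,CKL,Xu}. A systolic inequality for $C_2$ in high dimensions was proved in \cite{CLZ} under a generic regularity hypothesis, which we do not need.

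\subsection{Final remark}
Condition \eqref{eq:top} also holds for the connected sum of $M^{n-m}\times\T^m$ with any oriented manifold, compact or not. The passage to a covering in Theorems \ref{thm:CH} and \ref{thm:main} cannot be omitted. For example, the mapping torus of an irrational rotation of $\Sp^2$, multiplied by $\R$, has $C_2=0$ but is not a Riemannian product $E\times\Sp^1\times\R$.

\medskip
Section \ref{sec:rec} contains the recursion theorem. Theorems \ref{thm:main} and \ref{thm:biric} are proved in Section \ref{sec:split}, and Theorem \ref{thm:examples} in Section \ref{sec:ex}.

\section{Reduction of weighted curvatures along singular slices}\label{sec:rec}

In this section Riemannian manifolds are oriented and have no boundary, but they may be incomplete or disconnected. For smooth functions $f,v$ on such a manifold $X$, write $\Delta_f=\Delta+\langle\nabla f,\nabla\,\cdot\,\rangle$ and
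\[
\mR_a(X,f)=\tfrac12R_X-\Delta f-a|\nabla f|^2,\qquad
\mR_a(X,f,v)=\mR_a(X,f)-\Delta_fv-|\nabla v|^2 .
\]
All derivatives here are intrinsic to $X$. We often use the inequality
\begin{equation}\label{eq:cs}
p|x|^2+q|y|^2\ge(p^{-1}+q^{-1})^{-1}|x\pm y|^2\qquad(p,q>0).
\end{equation}

\begin{definition}
A \emph{slice} in $Y^{j+1}$ is a compact set $\Sigma=X\sqcup\mS\subset Y$ with the following properties. The set $\mS$ is compact, has Hausdorff dimension at most $j-7$, and is empty if $j\le6$. The set $X$ is a smooth oriented embedded hypersurface with finite area and bounded mean curvature. Finally, $\int_Xd\eta=0$ for every $(j-1)$-form $\eta$ that is smooth near $\Sigma$.
\end{definition}

Slices arise as $\mu$-bubbles. We write $A$ for the second fundamental form and $H=\tr A=\dv_X\nu$.

\begin{lemma}\label{lem:bubble}
Let $f,\theta\in C^\infty(Y)$. Suppose that $\pm T$ are regular values of $\theta$ and that $\{|\theta|\le T\}$ is compact. Let $h$ be smooth on $U=\{|\theta|<T\}$, with $h\to\pm\infty$ as $\theta\to\pm T$. Then there is a set $G$ with $\{\theta\ge T\}\subset G\subset\{\theta>-T\}$ whose boundary is a slice $\Sigma=X\sqcup\mS\subset U$, possibly empty. For the outer normal $\nu$ we have $H=h-f_\nu$. Moreover, there is $v\in C^\infty(X)$ such that, for every $a$,
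\begin{equation}\label{eq:step}
\mR_a(X,f,v)\ge\mR_a(Y,f)+\tfrac12|A|^2+\tfrac12h^2+(a-\tfrac12)f_\nu^2-|\nabla^Yh|\quad\text{on }X.
\end{equation}
\end{lemma}

\begin{proof}
Minimize $\int_{\partial^*G}e^f-\int_U(1_G-1_{\{\theta>0\}})he^f$. The standard barrier argument gives, in every dimension, a minimizer whose boundary is a compact subset of $U$; see \cite[Section 5]{Gro} and \cite[Proposition 12]{CL}. The minimizer is an almost minimizer of perimeter in the metric $e^{2f/j}g_Y$. Its boundary is therefore smooth outside a compact set of dimension at most $j-7$ \cite{Mag,Mor}. The first and second variations give $H=h-f_\nu$ and, for $\varphi\in C_c^\infty(X)$,
\begin{equation}\label{eq:stab}
\int_Xe^f|\nabla\varphi|^2\ge\int_Xe^fV\varphi^2,\qquad V=|A|^2+\Ric_Y(\nu,\nu)-\nabla^2f(\nu,\nu)+h_\nu .
\end{equation}
Hence each component of $X$ has a smooth positive function $e^v$ with $-\Delta_fe^v\ge Ve^v$. On a compact component take the first eigenfunction. On a noncompact one use the exhaustion argument of \cite[Theorem 1]{FCS}, which does not need completeness. Thus $-\Delta_fv-|\nabla v|^2\ge V$.

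The Gauss equation gives $|A|^2+\Ric_Y(\nu,\nu)=\frac12(R_Y-R_X+|A|^2+H^2)$. Also $\Delta_Yf=\Delta_Xf+Hf_\nu+\nabla^2f(\nu,\nu)$. Therefore
\[
V=\mR_a(Y,f)-\mR_a(X,f)+\tfrac12|A|^2+\tfrac12(H+f_\nu)^2+(a-\tfrac12)f_\nu^2+h_\nu,
\]
and \eqref{eq:step} follows.
\end{proof}

The next lemma is the only analytic input concerning the singular set.

\begin{lemma}\label{lem:hardy}
Let $\Sigma=X\sqcup\mS$ be a slice in $Y^{j+1}$, let $f$ be smooth near $\Sigma$, and let $\delta>0$. There are smooth functions $\psi$, $\tau$ and $B>0$ on $X$ such that $\tau$ and $B$ tend to $+\infty$ at $\mS$, $|\nabla\tau|\le B$, and
\[
-\Delta_f\psi\ge2|\nabla\psi|^2+2|\nabla\log B|^2+2B^2-\delta .
\]
\end{lemma}

\begin{proof}
If $\mS=\emptyset$, take $\psi=\tau=0$ and $B$ a small constant. Otherwise $j\ge7$, and we set $q=j-\frac{13}2$. Embed a neighborhood of $\Sigma$ in $Y$ isometrically in a Euclidean space. The mean curvature vector $\mathbf h$ of $X$ in that space is bounded, and so is $\nabla f$. For $y\in\mS$ let $r(x)=|x-y|$. On $X$,
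\[
-\Delta r^{-s}=s\,r^{-s-2}\big(j+\langle\mathbf h,x-y\rangle-(s+2)|\nabla r|^2\big).
\]
For $s\in\{q,q+4\}$ we have $s(j-2-s)\ge\frac94$. So there are constants $C,C_0$, independent of $y$, with
\begin{equation}\label{eq:kernel}
-\Delta_fr^{-s}\ge\tfrac94r^{-s-2}-Cr^{-s-1}\ge2r^{-s-2}-C_0 .
\end{equation}

Choose $\ell>0$ and then $\mu_0>0$ so that $\frac12\ell^2+\frac14C_0\mu_0(1+\ell^{-4})\le\delta$. Since $\mathcal H^q(\mS)=0$, for each $l\ge1$ we can cover $\mS$ by finitely many open balls with centers $y_{li}\in\mS$ and radii $r_{li}$ satisfying $\sum_ir_{li}^q\le2^{-l}\mu_0$. Let $\mu$ be the measure with an atom of mass $r_{li}^q$ at each $y_{li}$. Its total mass is at most $\mu_0$. For $s\ge0$ define smooth functions on $X$ by
\[
w_s(x)=\int|x-y|^{-s}\,d\mu(y),\qquad W_s=\ell^{s-q}+w_s .
\]
Each $l$ contributes at least $1$ to $w_q$ in a neighborhood of $\mS$. Hence $W_q\to\infty$ at $\mS$. Set
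\[
\psi=\tfrac14\log(W_qW_{q+4}),\qquad 2B=\Big(\frac{W_{q+4}}{W_q}\Big)^{1/4},\qquad\tau=\frac1{2q}\log W_q .
\]
By H\"older's inequality, $\log W_s$ is convex in $s$. Comparing secant slopes gives
\begin{equation}\label{eq:convex}
\Big(\frac{W_q}{W_0}\Big)^{1/q}\le\frac{W_{q+1}}{W_q}\le2B\le\Big(\frac{W_{q+6}}{W_{q+4}}\Big)^{1/2}.
\end{equation}
As $W_0$ is constant, $B\to\infty$ at $\mS$. As $|\nabla W_q|\le qW_{q+1}$, we have $|\nabla\tau|\le B$.

Put $Z_1=\nabla\log W_q$ and $Z_2=\nabla\log W_{q+4}$. Integrate \eqref{eq:kernel} against $\mu$, and use $W_q\ge1$ and $W_{q+4}\ge\ell^4$. This gives
\[
-\Delta_f\psi\ge\tfrac14(|Z_1|^2+|Z_2|^2)+\frac{w_{q+6}}{2W_{q+4}}-\tfrac14C_0\mu_0(1+\ell^{-4}).
\]
The first term equals $\frac18|Z_1+Z_2|^2+\frac18|Z_2-Z_1|^2=2|\nabla\psi|^2+2|\nabla\log B|^2$. By \eqref{eq:convex}, the second is at least $2B^2-\frac12\ell^2$.
\end{proof}

Let $\vol_k$ be the round volume form of total mass one on the unit sphere $\Sp^k$. For $k=0$ it is the function with values $\pm\frac12$. For $b>0$ put $\mE_X(b)=b^2+|\nabla^X\log b|^2$. We now prove the recursion theorem.

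\begin{theorem}\label{thm:rec}
Let $1\le d\le6$, $k\ge1$, $a>\frac12$ and $\Lambda\ge0$. Let $\Sigma=X\sqcup\mS$ be a slice of dimension $k+d$ in $Y$, and let $v\in C^\infty(X)$. Suppose that functions $f$ and $b>0$, a map $F$ into $\Sp^k$, and a closed $d$-form $\Omega$ are smooth near $\Sigma$ in $Y$, and that
\begin{equation}\label{eq:large}
\|dF|_{TX}\|\le b,\qquad\int_XF^*\vol_k\wedge\,\Omega\ne0 .
\end{equation}
Then there is a slice $\Sigma'=X'\sqcup\mS'$ in $X$, with data $v',f',b',F'$ of the same kind, such that $F'$ maps into $\Sp^{k-1}$, \eqref{eq:large} holds for the primed data and the same $\Omega$, and on $X'$
\begin{multline}\label{eq:rec}
\mR_{a'}(X',f',v')-\Lambda\mE_{X'}(b')\\
\ge\mR_a(X,f,v)-(6\Lambda+400)\mE_X(b)+\tfrac12|A'|^2+\epsilon H'^2 .
\end{multline}
Here $A'$ and $H'$ refer to $X'\subset X$. The constants $a'>\frac12$ and $\epsilon>0$ depend only on $a$.
\end{theorem}

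\begin{proof}
All gradients are taken on $X$, and $\mE=\mE_X$. Apply Lemma \ref{lem:hardy} with $\delta=\min_\Sigma b^2$. Set $f'=f+v+\psi$, and define $a'$ by $(a'-\frac12)^{-1}=(a-\frac12)^{-1}+6$.

\claim{1} $\mR_{a'}(X,f')\ge\mR_a(X,f,v)-\mE(b)+2B^2+2|\nabla\log B|^2$.
\smallskip

Write $\phi=v+\psi$. From the definitions,
\[
\tfrac12R_X-\Delta f'=\mR_a(X,f,v)+(-\Delta_f\psi-2|\nabla\psi|^2)+I,
\]
where $I=a|\nabla f|^2+\langle\nabla f,\nabla\phi\rangle+|\nabla v|^2+2|\nabla\psi|^2$. By \eqref{eq:cs}, $|\nabla v|^2+2|\nabla\psi|^2\ge\frac23|\nabla\phi|^2$. Using \eqref{eq:cs} once more,
\[
I\ge\tfrac12|\nabla f'|^2+(a-\tfrac12)|\nabla f|^2+\tfrac16|\nabla\phi|^2\ge a'|\nabla f'|^2 .
\]
The claim follows from Lemma \ref{lem:hardy}.

\medskip
Since $\dim\mS<k$, the set $F(\mS)$ has measure zero. Choose $p\in\Sp^k$ with $\pm p\notin F(\mS)$, and put $z=\langle F,p\rangle$. On $\{|z|<1\}$ define
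\[
F'=\frac{F-zp}{\sqrt{1-z^2}},\qquad b'=\frac b{\sqrt{1-z^2}} .
\]
Then $\|dF'\|\le b'$. From $|\nabla z|\le b\sqrt{1-z^2}$ we get $|\nabla\log b'|\le|\nabla\log b|+b'$. Hence
\begin{equation}\label{eq:bprime}
\mE(b')\le\frac{3\,\mE(b)}{1-z^2}.
\end{equation}
Fix $z_0\in(\frac23,1)$ with $|z|<z_0$ on $\mS$. The function $\mE(b)$ is bounded, $B\to\infty$ at $\mS$, and the sets $\{\tau\ge t\}$ shrink to $\mS$ as $t\to\infty$. So there is $t_0$ such that
\begin{equation}\label{eq:tube}
|z|<z_0\quad\text{and}\quad\Lambda\mE(b')\le B^2\qquad\text{on }\{\tau\ge t_0\}.
\end{equation}
Choose a smooth function $\zeta$ with $0\le\zeta'\le\frac1{16}$, equal to $0$ on $(-\infty,t_0]$ and to $2\pi$ near $+\infty$. Define
\[
\theta=\pi z-\zeta(\tau)+s,\qquad\hat B=(256\pi^2b^2+B^2)^{1/2},\qquad h=\hat B\tan\theta .
\]
Here $s\in(-\frac\pi6,\frac\pi6)$ is chosen so that $\pm\frac\pi2$ are regular values of $\theta$, and $h$ is defined on $U=\{|\theta|<\frac\pi2\}$.

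\claim{2} The set $\{\theta\ge-\frac\pi2\}$ is compact in $X$ and lies in $\{z>-z_0\}$. We have $\theta>\frac\pi2$ on $\{z\ge z_0\}$. On $U$ we have $|z|<z_0$ and $\Lambda\mE(b')\le6\Lambda\mE(b)+B^2$.
\smallskip

Near $\mS$ we have $\theta\le-\pi+s<-\frac\pi2$, which gives compactness. Where $|z|\ge z_0$, \eqref{eq:tube} gives $\tau<t_0$. There $\theta=\pi z+s$ has the sign of $z$ and $|\theta|>\frac\pi2$. At a point of $U$, either $\tau\ge t_0$ and \eqref{eq:tube} applies, or $\tau<t_0$. In the latter case $|z|<\frac23$, and \eqref{eq:bprime} gives $\mE(b')\le6\mE(b)$. This proves the claim.

\medskip
Apply Lemma \ref{lem:bubble} in $X$ to $f'$, $\theta$ and $h$. We obtain $G$, the slice $\Sigma'=\partial G\subset U$, and $v'$. By Claim 2, $F'$ and $b'$ are smooth near $\Sigma'$.

\claim{3} Inequality \eqref{eq:rec} holds.
\smallskip

We have $|\nabla\theta|\le\pi b+B/16\le\hat B/8$. Also $\nabla\log\hat B$ is a convex combination of $\nabla\log b$ and $\nabla\log B$. Therefore
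\begin{align*}
|\nabla h|&\le|h||\nabla\log\hat B|+\tfrac18(\hat B^2+h^2)\le\tfrac38h^2+|\nabla\log\hat B|^2+\tfrac18\hat B^2\\
&\le\tfrac38h^2+|\nabla\log B|^2+B^2+399\,\mE(b).
\end{align*}
Together with \eqref{eq:step} and Claim 1, this gives
\[
\mR_{a'}(X',f',v')\ge\mR_a(X,f,v)-400\,\mE(b)+B^2+\tfrac12|A'|^2+\tfrac18h^2+(a'-\tfrac12)(f'_\nu)^2 .
\]
Since $H'=h-f'_\nu$, the last two terms add up to at least $\epsilon H'^2$ by \eqref{eq:cs}. Now use Claim 2 and $\mE_{X'}(b')\le\mE(b')$.

\claim{4} $\int_{X'}F'^*\vol_{k-1}\wedge\,\Omega=\pm\int_XF^*\vol_k\wedge\,\Omega$.
\smallskip

Pull $\vol_{k-1}$ back to $\Sp^k\setminus\{\pm p\}$ by the projection onto the equator. Multiply it by a function of the height $\langle\cdot,p\rangle$ that equals $1$ on $[-1,z_0]$ and $0$ near $1$. The resulting form $\eta$ is smooth on $\Sp^k\setminus\{-p\}$. Its differential extends by zero to a form $\eta_1$ on $\Sp^k$, supported at heights at least $z_0$, with integral $\pm1$. By Claim 2, $\overline G$ is compact in $X$, lies in $\{z>-z_0\}$, and contains $\{z\ge z_0\}$. Stokes' theorem for sets of finite perimeter gives
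\[
\int_{X'}F'^*\vol_{k-1}\wedge\,\Omega=\int_GF^*\eta_1\wedge\Omega=\int_XF^*\eta_1\wedge\Omega .
\]
Since $\eta_1\mp\vol_k$ is exact and $\Sigma$ is a slice, the claim follows.
\end{proof}

We identify classes in $H^1(N;\mathbb Z)$ with closed forms representing them, and write $\boldsymbol\alpha=\alpha_1\wedge\dots\wedge\alpha_{m-1}$.

\begin{corollary}\label{cor:iterate}
Let $m\ge2$, $d=n-m\le6$ and $a>\frac12$. Let $\Sigma=X\sqcup\mS$ be a slice in $N^n$ with $\int_X\boldsymbol\alpha\wedge\Omega\ne0$, where $\Omega$ is a closed $d$-form on $N$. Let $f\in C^\infty(N)$, $v\in C^\infty(X)$ and $\delta>0$. Then a finite cover of $N$ contains a chain of hypersurfaces $X_1\supset\dots\supset X_m=\Gamma$ such that $X_1$ is the preimage of $X$, $\Gamma$ is a nonempty closed $d$-manifold, and
\[
\int_\Gamma\Big(\mR_a(X,f,v)-\delta+\sum_{i=2}^m\big(\tfrac12|A_i|^2+\epsilon H_i^2\big)\Big)\le\frac12\int_\Gamma R_\Gamma .
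\]
Here $A_i$ and $H_i$ refer to $X_i\subset X_{i-1}$, and $\epsilon=\epsilon(n,a)>0$.
\end{corollary}

\begin{proof}
Put $\Lambda_m=0$ and $\Lambda_i=6\Lambda_{i+1}+400$. Choose a constant $b>0$ with $\Lambda_1b^2\le\delta$. The forms $\alpha_i$ define a map $N\to\R^{m-1}/\mathbb Z^{m-1}$. For a large integer $L$, pull back the covering by $\R^{m-1}/L\mathbb Z^{m-1}$. Compose the lifted map with a map of degree one to $\Sp^{m-1}$ whose Lipschitz constant is $O(1/L)$. The composite $F$ satisfies $\|dF\|\le b$ on the preimage of the compact set $\Sigma$, and
\[
\int_{X_1}F^*\vol_{m-1}\wedge\,\Omega=\int_X\boldsymbol\alpha\wedge\Omega\ne0 .
\]
Apply Theorem \ref{thm:rec} successively with $\Lambda=\Lambda_2,\dots,\Lambda_m$. The last slice $\Gamma$ is nonempty by \eqref{eq:large}, and it is smooth because $d\le6$. Add the inequalities \eqref{eq:rec} along $\Gamma$. The integrand in the statement is then at most $\mR_{a_m}(\Gamma,f_m,v_m)$, where $a_m>\frac12$, $f_m$ and $v_m$ are the final data. Finally,
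\begin{equation}\label{eq:last}
\mR_a(\Gamma,f,v)\le\tfrac12R_\Gamma-\Delta(f+v)\qquad\text{whenever }a\ge\tfrac14,
\end{equation}
because $a|\nabla f|^2+\langle\nabla f,\nabla v\rangle+|\nabla v|^2\ge0$. Integrate over $\Gamma$.
\end{proof}

\section{Splitting theorem}\label{sec:split}

Let $N$ be complete, connected and oriented, and assume \eqref{eq:top}. By Poincar\'e duality there are a closed $d$-form $\Omega$ and a closed connected oriented hypersurface $S_0$ with $\int_{S_0}\boldsymbol\alpha\wedge\Omega\ne0$. If $S_0$ does not separate, we pass to the infinite cyclic cover dual to it and replace $S_0$ by a lift. The curvature assumption lifts as well. So we may assume that $S_0$ separates. By Stokes' theorem both sides are noncompact, and $N$ has at least two ends.

It suffices to prove $\Ric\ge0$. Indeed, the Cheeger--Gromoll theorem \cite{CG} then gives $N=Z\times\R$ with $Z$ closed, and $\boldsymbol\alpha$ is nonzero in the cohomology of $Z$. By Bochner's formula, the harmonic representatives of the $\alpha_i$ on $Z$ are parallel and linearly independent. They define a submersion $Z\to\T^{m-1}$. If $E$ is a component of a fiber, the flows of the dual vector fields give a Riemannian covering $E\times\R^{m-1}\to Z$. A proper map of nonzero degree to $M\times\T^{m-1}\times\R$ is injective on compactly supported real cohomology, so it implies \eqref{eq:top}. It also gives two ends on $N$ itself, so the same argument applies without passing to a cover.

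For $m=1$ we use the following theorem of \cite{APX,CMMR}: a complete $n$-manifold with at least two ends and $\lambda_1(-\gamma\Delta+C_1)\ge0$ for some $\gamma<\frac4{n-1}$ has $\Ric\ge0$. From now on $m\ge2$.

Smoothing the signed distance to $S_0$ gives a proper function $\varrho:N\to\R$ with $|\nabla\varrho|\le1$ and regular level set $\varrho^{-1}(0)=S_0$ \cite[Lemma 2.1]{ZhuJ}. Fix $c>0$ and an even smooth function $\zeta_0\ge0$, supported in $[-1,1]$, with $\zeta_0(0)>0$. For small $s>0$, the solution of $y'=cy^2+s\zeta_0$, $y(0)=0$, is odd and increasing, and it blows up at $\pm T_s$, where $T_s=1+1/(cy(1))$. As $s\to0$, we have $y\to0$ locally smoothly, and $T_s$ passes through all large values. By Sard's theorem, $\pm T_s$ are regular values of $\varrho$ for some arbitrarily small $s$. The function $h=y(\varrho)$ is then admissible in Lemma \ref{lem:bubble} with $\theta=\varrho$, and
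\begin{equation}\label{eq:h}
|\nabla h|\le ch^2+s\zeta_0(\varrho).
\end{equation}
Given a continuous function $Q>0$, we can thus arrange $|\nabla h|\le ch^2+Q/2$. The resulting slice is homologous to $\pm S_0$, so $\int_X\boldsymbol\alpha\wedge\Omega\ne0$.

\subsection{The obstruction}
For an immersed surface $\Gamma$ in $N$, let $\II$ be its second fundamental form and $\vec H=\tr\II$. If $m=n-2$, the Gauss equation gives $K_\Gamma\le K(T\Gamma)+\frac14|\vec H|^2$, and $K(T\Gamma)\le\frac12R-C_{n-2}$. So every closed immersed surface satisfies
\begin{equation}\label{eq:GB}
2\pi\chi(\Gamma)\le\int_\Gamma\big(\tfrac12R-C_{n-2}+\tfrac14|\vec H|^2\big).
\end{equation}
The recursion theorem gives an inequality in the opposite direction. It requires no curvature assumption.

\begin{proposition}\label{prop:willmore}
Let $m=n-2$ and $a>\frac12$. There is $\epsilon=\epsilon(n,a)>0$ such that, for every smooth $f$ and continuous $Q>0$, some closed immersed surface $\Gamma$ in $N$ satisfies
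\[
\int_\Gamma\Big(\mR_a(N,f)-Q+(\tfrac14+\epsilon)|\vec H|^2+\epsilon|\II|^2\Big)<2\pi\chi(\Gamma).
\]
\end{proposition}

\begin{proof}
Choose $h$ with $|\nabla h|\le\frac38h^2+Q/2$. By \eqref{eq:step} and \eqref{eq:cs}, the first slice $\Sigma$ satisfies
\[
\mR_a(X,f,v)\ge\mR_a(N,f)-\tfrac12Q+\tfrac12|A_1|^2+\epsilon_1H_1^2,
\]
where $\epsilon_1=\epsilon_1(n,a)>0$. Apply Corollary \ref{cor:iterate} with $\delta<\frac12\min_\Sigma Q$. After decreasing $\epsilon_1$, we get
\[
\int_\Gamma\Big(\mR_a(N,f)-Q+\sum_{i=1}^m\big(\tfrac12|A_i|^2+\epsilon_1H_i^2\big)\Big)<2\pi\chi(\Gamma).
\]
Let $A$ be a symmetric form and $\sigma$ a $2$-plane. Then $\frac12|A|^2\ge\frac14(\tr_\sigma A)^2$, with equality only if $A$ is a multiple of the projection onto $\sigma$. So $\frac12|A|^2+\epsilon_1(\tr A)^2-\frac14(\tr_\sigma A)^2$ is positive definite in $A$. Hence, for some $\epsilon=\epsilon(n,a)>0$,
\[
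\tfrac12|A_i|^2+\epsilon_1H_i^2\ge(\tfrac14+\epsilon)(\tr_{T\Gamma}A_i)^2+\epsilon|A_i|^2 .
\]
The normals of the $X_i$ form an orthonormal normal frame along $\Gamma$. Thus $|\vec H|^2=\sum_i(\tr_{T\Gamma}A_i)^2$ and $|\II|^2\le\sum_i|A_i|^2$, and the proposition follows.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $\kappa>0$ and $a>1/\gamma(n,m)$. There is no smooth function $f$ for which $Q:=C_m-\Delta f-a|\nabla f|^2$ is positive on all of $N$.
\end{proposition}

\begin{proof}
Suppose that there is one. Note that $\mR_a(N,f)=\frac12R-C_m+Q$.

\smallskip
\textbf{Case 1:} $m=n-2$. Here $a>\frac12$, and Proposition \ref{prop:willmore} contradicts \eqref{eq:GB}.

\smallskip
\textbf{Case 2:} $m=n-1$. Here $a>\frac{n-1}{2n}$, that is, $a_1:=a-\frac{n-2}{2(n-1)}>\frac1{2n(n-1)}$. Hence there is $c>0$ such that, for all real $x,y$,
\[
a_1x^2-\frac{xy}{n-1}+\frac n{2(n-1)}y^2\ge cy^2 .
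\]
Choose $h$ with $|\nabla h|\le ch^2+Q/2$. Put $\phi=f/(n-1)$, $\tilde g=e^{2\phi}g$ and $\tilde h=e^{-\phi}h$. Then
\[
\tfrac12\tilde R=e^{-2\phi}(Q+a_1|\nabla f|^2),\qquad|\tilde\nabla\tilde h|_{\tilde g}\le e^{-2\phi}\Big(|\nabla h|+\frac{|h||\nabla f|}{n-1}\Big).
\]
Apply Lemma \ref{lem:bubble} in $(N,\tilde g)$ with weight $0$ and prescribed mean curvature $\tilde h$. Since $|\tilde A|^2\ge\tilde h^2/(n-1)$, we obtain
\[
\mR_1(X,0,v)\ge\tfrac12\tilde R+\frac n{2(n-1)}\tilde h^2-|\tilde\nabla\tilde h|_{\tilde g}\ge\tfrac12e^{-2\phi}Q .
\]
The right side has a positive minimum on the slice. This contradicts Corollary \ref{cor:iterate} for small $\delta$, because $R_\Gamma=0$ when $d=1$.

\smallskip
\textbf{Case 3:} $(n,m)=(5,2)$. Here $a>1$, and all slices are smooth. For small $c$, \eqref{eq:cs} gives $(\frac12-c)h^2+(a-\frac12)f_\nu^2\ge\frac14(h-f_\nu)^2$. Let $\Sigma$ be the slice obtained from $h$ with $|\nabla h|\le ch^2+Q/2$, and set $f'=f+v$. Since $|x|^2+\langle x,y\rangle+|y|^2\ge\frac34|x+y|^2$,
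\[
\mR_{3/4}(\Sigma,f')\ge\mR_a(\Sigma,f,v)\ge\tfrac12R-C_2+\tfrac12Q+\tfrac12|A_1|^2+\tfrac14H_1^2 .
\]
Let $\Gamma^3\subset\Sigma$ be the support of a minimizer of $\int e^{f'}$ in the nonzero homology class dual to $\alpha_1|_\Sigma$. The computation in Lemma \ref{lem:bubble} applies with $h=0$. With \eqref{eq:last}, it gives
\[
\frac12\int_\Gamma R_\Gamma\ge\int_\Gamma\Big(\tfrac12R-C_2+\tfrac12Q+\sum_{i=1}^2\big(\tfrac12|A_i|^2+\tfrac14H_i^2\big)\Big).
\]
Put $t_i=\tr_{T\Gamma}A_i$. Then
\[
\tfrac12|A_i|^2+\tfrac14H_i^2\ge\tfrac16t_i^2+\tfrac12(H_i-t_i)^2+\tfrac14H_i^2\ge\tfrac13t_i^2 .
\]
But the Gauss equation gives $\frac12R_\Gamma\le\frac12R-C_2+\frac13(t_1^2+t_2^2)$. This contradicts $Q>0$.
\end{proof}

\subsection{From the obstruction to rigidity}
We use a standard way of spreading positivity; compare \cite{Kaz}.

\begin{lemma}\label{lem:spread}
Let $V$ be continuous on $N$, and let $\gamma_1,\mu>0$. Suppose that, for some nonempty open set $O$,
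\[
\int_N\gamma_1|\nabla\varphi|^2+V\varphi^2\ge\mu\int_O\varphi^2\qquad\text{for all }\varphi\in C_c^\infty(N).
\]
If $0<a<1/\gamma_1$, there is a smooth $f$ with $V-\Delta f-a|\nabla f|^2>0$ on $N$.
\end{lemma}

\begin{proof}
Exhaust $N$ by compact connected smooth domains $W_i$ whose interiors meet $O$. By the Poincar\'e inequality, $\int a^{-1}|\nabla\varphi|^2+V\varphi^2\ge c_i\int_{W_i}\varphi^2$ with $c_i>0$. Averaging with weights $2^{-i}$ bounds the left side below by $\int Q\varphi^2$ for some continuous $Q>0$. Choose a smooth $V'$ with $V-Q\le V'<V$. By \cite{FCS} there is a smooth $u>0$ with $-a^{-1}\Delta u+V'u\ge0$. Take $f=a^{-1}\log u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We must show that $\Ric\ge0$.

\claim{1} $C_m\ge0$ pointwise.
\smallskip

We may assume $\gamma>0$. The function $f_0=\gamma\log u$ satisfies $C_m\ge\Delta f_0+\gamma^{-1}|\nabla f_0|^2$. Fix $\gamma_1\in(\gamma,\gamma(n,m))$. Integration by parts gives
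\[
\int\gamma_1|\nabla\varphi|^2+C_m\varphi^2\ge(\gamma^{-1}-\gamma_1^{-1})\int|\nabla f_0|^2\varphi^2 .
\]
If $u$ is not constant, Lemma \ref{lem:spread} with $1/\gamma(n,m)<a<1/\gamma_1$ contradicts Proposition \ref{prop:obstruction}. So $u$ is constant, and the claim follows.

\medskip
The pair $(5,2)$ is completed in Section \ref{sec:biric}. Assume now that $d\le2$. Then $R\ge0$. For $d=2$ this follows by summing $K(e_p,e_q)\le\frac12R$ over all $p<q$.

Suppose that $\Ric$ has a negative direction somewhere. Choose a compactly supported $1$-form $\omega$ with $\int\Ric(\omega,\omega)<0$. Let $0\le\xi\le1$ be a compactly supported smooth function equal to $1$ on $\operatorname{supp}\omega$. The metrics $g_t=g+t\,\omega\otimes\omega$, $0<t\le1$, are complete and satisfy $g_t\ge g$.

\claim{2} Given $L\ge0$, for every sufficiently small $t$ there are a smooth $f$ and a continuous $Q>0$ with $\mR_1((N,g_t),f)=\frac12R+Lt^2\xi+Q$.
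\smallskip

Let $V_t=\frac12(R_{g_t}-R)-Lt^2\xi$. It is supported in a fixed compact connected smooth domain $W$, and $|V_t|\le Ct$. By the first variation of scalar curvature,
\[
\int V_t\,dV_{g_t}=-\frac t2\int\Ric(\omega,\omega)\,dV_g+O(t^2).
\]
On $W$, write $\varphi=\bar\varphi+\varphi_0$, where $\bar\varphi$ is the $g_t$-mean of $\varphi$. For small $t$,
\[
\int V_t\varphi^2\,dV_{g_t}\ge ct\bar\varphi^2-Ct\int_W\varphi_0^2\,dV_{g_t}
\]
with $c,C>0$ independent of $t$. By the Poincar\'e inequality on $W$, the hypothesis of Lemma \ref{lem:spread} holds in $(N,g_t)$ with $\gamma_1=\frac12$. Apply that lemma with $a=1$.

\medskip
If $d=1$, Claim 2 contradicts Proposition \ref{prop:obstruction} for $g_t$. Let $d=2$, and let $\epsilon=\epsilon(n,1)$ be the constant of Proposition \ref{prop:willmore}. We use a subscript $t$ for quantities computed and measured in $g_t$.

\claim{3} There is $C_1$, independent of $t$, such that every immersed surface satisfies
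\[
\tfrac14|\vec H|^2\le(\tfrac14+\epsilon)|\vec H_t|^2+C_1t^2\xi\,(1+|\II_t|^2).
\]

Let $\pi^\perp$ be the $g$-orthogonal projection onto the normal space. Since it annihilates tangent vectors,
\[
\II=\pi^\perp\big(\II_t-(\nabla^{g_t}-\nabla^g)\big).
\]
The two metrics and the two connections differ by $O(t)\xi$. Also $|\pi^\perp w|_g\le|w|_{g_t}$ for every vector $w$. Taking the trace gives $|\vec H|\le|\vec H_t|+Ct\xi(1+|\II_t|)$, and the claim follows by squaring.

\medskip
Take $L=C_1$ in Claim 2, and take $t$ so small that also $C_1t^2\le\epsilon$. Proposition \ref{prop:willmore} for $g_t$ gives a closed surface with
\[
\int_\Gamma\Big(\tfrac12R+C_1t^2\xi+(\tfrac14+\epsilon)|\vec H_t|^2+\epsilon|\II_t|^2\Big)d\sigma_t<2\pi\chi(\Gamma).
\]
By Claim 3, the integrand is at least $\frac12R+\frac14|\vec H|^2$, which is nonnegative. The area elements satisfy $d\sigma_t\ge d\sigma$. Hence
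\[
\int_\Gamma\big(\tfrac12R+\tfrac14|\vec H|^2\big)d\sigma<2\pi\chi(\Gamma).
\]
Since $C_{n-2}\ge0$, this contradicts \eqref{eq:GB} for $g$.
\end{proof}

\subsection{The case $m=2$}\label{sec:biric}
In this subsection $N$ is complete and oriented, and $C_2\ge0$. For a two-sided hypersurface $X$ and a unit tangent vector $e$, the Gauss equation reads
\begin{equation}\label{eq:gauss2}
|A|^2+\Ric(\nu,\nu)+\Ric_X(e,e)=C_2(\nu,e)+q,
\end{equation}
where $q=|A|^2-|Ae|^2+HA(e,e)$. Always $q\ge-|H||A|$. If $H=0$, then $q\ge|A|^2/(n-1)$. If $n=5$, then $q\ge c_0|A|^2$ for some $c_0>0$. To see the last fact, take $e=e_1$ and write
\[
q=A_{11}^2+A_{11}\sum_{i=2}^4A_{ii}+\sum_{i,l=2}^4A_{il}^2+\sum_{i=2}^4A_{1i}^2;
\]
this is positive definite because $x^2+xy+y^2/3$ is.

Let $\omega$ be a harmonic $1$-form on a closed hypersurface $\Sigma$. Combine Bochner's formula, the refined Kato inequality $|\nabla|\omega||^2\le\frac{n-2}{n-1}|\nabla\omega|^2$, and \eqref{eq:gauss2} with $e=\omega/|\omega|$. The result is
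\begin{equation}\label{eq:bochner}
\int_\Sigma|\nabla|\omega||^2-\big(|A|^2+\Ric(\nu,\nu)\big)|\omega|^2\le-\int_\Sigma\Big(\frac{|\nabla\omega|^2}{n-1}+q|\omega|^2\Big).
\end{equation}

\begin{proposition}\label{prop:foliation}
Suppose that a closed connected oriented immersed hypersurface $\Sigma$ with $b_1(\Sigma)>0$ has least area among the immersions homotopic to it. Then $\Ric\ge0$ on $N$.
\end{proposition}

\begin{proof}
Apply stability and \eqref{eq:bochner} to a nonzero harmonic form $\omega$. We get $A=0$ and $\nabla\omega=0$. The constant $|\omega|$ attains equality in the stability inequality, so $\Ric(\nu,\nu)=0$. The Jacobi operator is thus $-\Delta$. As in \cite{BBN}, the implicit function theorem gives a foliation near $\Sigma=\Sigma_0$ by immersed leaves $\Sigma_t$ of constant mean curvature $H(t)$, with lapse $\phi>0$. It satisfies
\[
H'(t)=-\Delta\phi-\big(|A|^2+\Ric(\nu,\nu)\big)\phi .
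\]
Multiply by $|\omega_t|^2/\phi$, where $\omega_t\ne0$ is harmonic on $\Sigma_t$, and integrate. Using $-\int|\omega_t|^2\Delta\phi/\phi\le\int|\nabla|\omega_t||^2$ and \eqref{eq:bochner}, we get
\[
H'(t)\int_{\Sigma_t}\frac{|\omega_t|^2}\phi\le|H(t)|\int_{\Sigma_t}|A||\omega_t|^2 .
\]
So $H'\le C|H|$. Since $H(0)=0$, it follows that $tH(t)\le0$. Hence no leaf has larger area than $\Sigma$, and every leaf is a minimizer. By the first part of the proof, every leaf has $A=0$ and $\Ric(\nu,\nu)=0$. Then $\phi$ is constant on each leaf, and the metric is a product near $\Sigma$.

Consider the set of $T\ge0$ for which the normal exponential map is a local isometry on the product $\Sigma\times[-T,T]$. This set is closed. It is also open, since the two boundary leaves are again minimizers. So the product $\Sigma\times\R$ covers $N$ isometrically. Finally, \eqref{eq:gauss2} gives $\Ric_\Sigma\ge0$.
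\end{proof}

The pointwise statement for the pair $(5,2)$ is due to \cite{CH} under their topological hypothesis. We give a short proof under \eqref{eq:top}, using a limiting argument as in \cite{ZhuJ}.

\begin{proof}[Completion of the proof of Theorem \ref{thm:main} for $(n,m)=(5,2)$]
Take $h_i$ as in \eqref{eq:h}, with $c=c_0/8$ and $s_i\to0$. Let $\partial G_i$ be the corresponding smooth bubbles with $f=0$. Since $h_i$ has the sign of $\varrho$, comparison with $\{\varrho>0\}$ shows that $\partial G_i$ has area at most that of $S_0$. A subsequence converges locally smoothly, with multiplicity one, to a perimeter minimizing boundary $\partial G$ of finite area.

Some component $\Sigma_i$ of $\partial G_i$ carries a nonzero harmonic form $\omega_i$, because $\alpha_1$ is not exact on $\partial G_i$. Combine \eqref{eq:stab}, \eqref{eq:bochner} and $h_i^2=H^2\le4|A|^2$. This gives
\begin{equation}\label{eq:limit}
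\int_{\Sigma_i}\tfrac14|\nabla\omega_i|^2+\tfrac12c_0|A|^2|\omega_i|^2\le s_i\int_{\Sigma_i}\zeta_0(\varrho)|\omega_i|^2 .
\end{equation}
The right side is nonzero. Otherwise $\omega_i$ would be parallel and $A=0$. Then $h_i=0$ on $\Sigma_i$, so $\Sigma_i=S_0$, where $\zeta_0(\varrho)>0$, a contradiction.

Choose $x_i\in\Sigma_i\cap\{|\varrho|\le1\}$ to maximize the $L^2$ norm of $\omega_i$ on the intrinsic unit ball about $x_i$. Normalize this maximum to be one. A bounded number of such balls cover $\Sigma_i\cap\{|\varrho|\le1\}$, so the right side of \eqref{eq:limit} tends to zero. Let $\Sigma$ be the component of $\partial G$ through a limit point of the $x_i$. By the Poincar\'e inequality and Rellich's theorem, a subsequence of the $\omega_i$ converges in $L^2_{\rm loc}$ to a nonzero parallel form $\omega$ on $\Sigma$. By \eqref{eq:limit}, $A=0$ on $\Sigma$.

Since $\Ric_\Sigma(\omega,\omega)=0$, \eqref{eq:gauss2} gives $\Ric(\nu,\nu)\ge0$. As $\Sigma$ is complete and stable and has finite area, cutoff functions show that $\Ric(\nu,\nu)=0$. Then \eqref{eq:gauss2} gives $\Ric_\Sigma\ge0$. A complete manifold with nonnegative Ricci curvature and finite volume is compact \cite{Yau}. Thus $\Sigma$ is closed and $b_1(\Sigma)>0$. As a component of a minimizing boundary, it minimizes area in its homology class. Proposition \ref{prop:foliation} now applies.
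\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:biric}]
Write $j=n-1$ and $\alpha=\alpha_1$. Choose a closed form $\Omega$ with $\int_N\beta\wedge\alpha\wedge\Omega\ne0$, and a mass minimizing integral cycle dual to $\beta$. We use its standard regularity theory \cite[Chapter 7]{Sim}. Some component $X$ of its regular set has $\int_X\alpha\wedge\Omega\ne0$. This $X$ is minimal and stable, and it has area at most $Cr^j$ in balls of radius $r$. The set $\mS=\overline X\setminus X$ has dimension at most $j-7$.

If $\mS\ne\emptyset$, cover it by finitely many balls $\mathbb B_{r_i}(x_i)$ with $\sum r_i^{j-4}$ arbitrarily small. There is a Lipschitz cutoff $\eta$, compactly supported in $X$ and equal to $1$ outside the doubled balls, with
\begin{equation}\label{eq:cutoff}
|\nabla\eta|^2\le\sum_ir_i^{-2}1_{\mathbb B_{2r_i}(x_i)} .
\end{equation}
These cutoffs show that $X$ is a cycle. Its mass splits off from that of the minimizer, so $X$ minimizes mass in its own homology class.

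\claim{1} $X$ is totally geodesic.
\smallskip

For $0<\lambda\le1$, minimize $\int_X|\alpha+du|^2+\lambda u^2$ among functions vanishing outside a compact smooth domain of $X$. The minimizer solves $\dv(\alpha+du)=\lambda u$ in that domain. Since $X$ is minimal, $\dv_X\alpha$ is bounded, and the maximum principle gives $|u|\le C/\lambda$. Testing with $u$ times the square of an ambient cutoff gives $\int_{X\cap\mathbb B_r}|du|^2\le C_\lambda r^{j-2}$. Let the domains exhaust $X$. We obtain a smooth form $\omega=\alpha+du$ on $X$ with $\dv\omega=\lambda u$ and
\begin{gather*}
\int_X|\omega|^2+\lambda u^2\le\int_X|\alpha|^2,\qquad\int_X\omega\wedge\Omega=\int_X\alpha\wedge\Omega,\\
\int_{X\cap\mathbb B_r}|\omega|^2\le C_\lambda r^{j-2}.
\end{gather*}
Bochner's formula reads
\[
\tfrac12\Delta|\omega|^2=|\nabla\omega|^2+\Ric_X(\omega,\omega)+\lambda\langle\omega,\omega-\alpha\rangle,
\]
and the last term is at least $-\frac\lambda4|\alpha|^2$. Insert $\eta|\omega|$ into the stability inequality, integrate by parts, and use \eqref{eq:gauss2}. This gives
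\[
\int_X\eta^2\Big(\frac1j|A|^2|\omega|^2+|\nabla\omega|^2-|\nabla|\omega||^2\Big)\le\int_X|\nabla\eta|^2|\omega|^2+\frac\lambda4\int_X|\alpha|^2 .
\]
By \eqref{eq:cutoff}, the first term on the right is at most $C_\lambda\sum r_i^{j-4}$. So we may take $\eta=1$ and drop that term.

Now let $\lambda\to0$. We have $d\omega=0$, $d\dv\omega=\lambda(\omega-\alpha)$, and $\dv\omega\to0$ in $L^2$. By elliptic estimates, a subsequence converges locally smoothly, and weakly in $L^2$, to a closed and coclosed form $\omega_0$. It is nonzero because the pairing with $\Omega$ is preserved. On $\{\omega_0\ne0\}$ we get $A=0$ and $|\nabla\omega_0|=|\nabla|\omega_0||$. By the refined Kato inequality, $\omega_0$ is parallel there. Hence this set is open and closed, so it is all of $X$.

\claim{2} $\overline X$ is smooth.
\smallskip

By Claim 1, every tangent cone of $X$ has totally geodesic regular part. Its singular set has codimension at least $7$, so its support is a union of hyperplanes. Two distinct hyperplanes would meet in a singular set of codimension one, so there is only one. A minimizing hypersurface with a planar tangent cone at a point is regular there.

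\medskip
Thus $\overline X$ is a closed connected minimizing hypersurface on which $\alpha$ is not exact. Proposition \ref{prop:foliation} gives $\Ric\ge0$. The classes $\beta$ and $\alpha$ then have linearly independent parallel representatives. These give the covering $E\times\R^2\to N$, as at the beginning of this section.
\end{proof}

\section{Construction of examples}\label{sec:ex}

The metrics below are warped products of the kind used by Xu \cite{Xu} and Chen--Hong \cite{CH}. For $d=1$ they reduce to the examples of \cite{Liu}.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Let $k=m-1$. Put $y(r)=r^2$ if $d\ge2$, and $y(r)=-r^2$ if $d=1$. For $\lambda\in\R$ and $\varepsilon>0$, consider the complete metric
\[
g=dr^2+\varepsilon^2e^{-2y}g_{\Sp^d}+e^{2\lambda y}g_{\T^k}.
\]
Use indices $p,q$ for the sphere and $i,l$ for the flat torus. In an adapted orthonormal frame the curvature operator is diagonal, with eigenvalues
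\begin{gather*}
K_{pq}=\varepsilon^{-2}e^{2y}-y'^2,\qquad K_{rp}=y''-y'^2,\qquad K_{ip}=\lambda y'^2,\\
K_{ri}=-\lambda y''-\lambda^2y'^2,\qquad K_{il}=-\lambda^2y'^2 .
\end{gather*}

For any $m$-plane $P$, the number $\frac12R-C_m(P)$ is the trace of the curvature operator on $\Lambda^2P^\perp$. It is at most the sum of the $\binom d2$ largest eigenvalues. If $d\ge2$ and $\varepsilon$ is small, these are the $K_{pq}$ at every point, since all other eigenvalues are $O(1+r^2)$. If $d=1$, then $C_m(P)$ does not depend on $P$. In both cases the minimum of $C_m(P)$ is attained at the tangent plane of $\R\times\T^k$. Therefore
\[
C_m=(d-k\lambda)y''+\Big(kd\lambda-d-\frac{km}2\lambda^2\Big)y'^2,\qquad\Delta y=y''-(d-k\lambda)y'^2 .
\]

Suppose that $\kappa=2m-kd\le0$. Then $d\ge3$. The choice $\lambda=d/m$ gives
\[
C_m=\frac dm\Big(y''-\frac\kappa2y'^2\Big)\ge\frac{2d}m .
\]

Suppose that $\kappa>0$. Choose $\lambda=d-2$, and put $\kappa'=\kappa+d-2=d-k\lambda>0$. Then $C_m=\kappa'(y''-\frac\kappa2y'^2)$. Let $\gamma\ge\gamma(n,m)=2\kappa/\kappa'$ and $u=e^{\kappa y/\gamma}$. We compute
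\begin{align*}
C_m-\gamma\frac{\Delta u}u&=\kappa'\Big(y''-\frac\kappa2y'^2\Big)-\kappa(y''-\kappa'y'^2)-\frac{\kappa^2}\gamma y'^2\\
&\ge(d-2)y''\ge0 .
\end{align*}
On the other hand, $\Ric(\partial_r,\partial_r)=\kappa'y''-(d+k\lambda^2)y'^2$ is negative for large $|r|$.
\end{proof}

\end{document}
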